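\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\Lh}{L^{\mathrm{hom}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
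\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\title{On the optimality of Strassen's homogenisation\\ of arithmetic circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many nonscalar multiplications it costs, in the worst case, to make an arithmetic circuit homogeneous.
A construction of Strassen from 1973 produces all homogeneous components of degree at most $d$ and multiplies the number of multiplications by at most $\binom d2$.
We prove that, over every field and for every $d\ge 2$, this factor cannot be replaced by a smaller number.
A factor of order $d^2$ is needed even for one component of one polynomial.
The same holds for multigradings. For instance, the optimal factor for set-multilinearisation is $3^d-2^{d+1}+1$.
In addition, we show that there are forms of degree $d$ for which homogeneous circuits need $\Omega(d)$ times as many multiplications as general circuits.
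The proofs apply the substitution method to tensors with polynomial entries.
\end{abstract}

\section{Introduction}\label{sec_intro}

Let $u=u_0+u_1+\dotsb$ and $v=v_0+v_1+\dotsb$ be polynomials over a field $\kk$, written as sums of homogeneous components.
The components of their product are
\begin{equation}\label{equ_product}
   (uv)_k=u_0v_k+u_1v_{k-1}+\dotsb+u_kv_0 .
\end{equation}
Since $u_0$ and $v_0$ are scalars, the components of degree at most $d$ involve $\binom d2$ products of non-constant forms.
Strassen \cite{strassen} applied \eqref{equ_product} at every step of a computation, and so obtained a computation which handles only homogeneous polynomials.
This procedure is called \emph{homogenisation}.
It underlies the elimination of divisions, depth reduction, and many lower bound arguments, see \cite[Ch.~7]{bcs} and \cite[Ch.~2]{sy}.

To be precise, a \emph{circuit of size $L$} is a sequence of polynomials $g_t=u_tv_t$ for $1\le t\le L$, called \emph{gates}, in which $u_t$ and $v_t$ are linear combinations of $1$, the variables, and $g_1,\dotsc,g_{t-1}$.
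The circuit \emph{computes} every linear combination of $1$, the variables, and its gates.
It is \emph{homogeneous} if all $u_t$ and $v_t$ are homogeneous polynomials.
For a finite family $\cF$ of polynomials, the \emph{nonscalar complexity} $L(\cF)$ is the least size of a circuit computing every member of $\cF$.
If the members are forms, $\Lh(\cF)$ denotes the least size of a homogeneous circuit computing them.
Let $\cF_{\le d}$ be the family of all components of degree at most $d$ of the members of $\cF$.
Homogenisation gives
\begin{equation}\label{equ_strassen}
   \Lh(\cF_{\le d})\le \binom d2\, L(\cF).
\end{equation}

\begin{problem}[Cost of homogenisation]\label{prob_cost}
Can the factor $\binom d2$ in \eqref{equ_strassen} be improved?
\end{problem}

One might expect that it can.
Formula \eqref{equ_product} is a convolution, and by interpolation it needs only $O(d)$ multiplications, although these are not homogeneous.
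The obvious lower bound for the factor is also linear: one gate may have $d-1$ linearly independent components of degrees $2,\dotsc,d$.
Our main result is that no improvement is possible.

\begin{thm}\label{thm_intro_hom}
Let $\kk$ be any field and let $0<\varepsilon<1$.
\begin{enumerate}
 \item For every $d\ge 2$ there is a finite family $\cF$ of polynomials over $\kk$ such that
 \[
    \Lh(\cF_{\le d})\ge (1-\varepsilon)\binom d2\, L(\cF)>0 .
 \]
 \item For every $d\ge 3$ there is a polynomial $F$ over $\kk$, of degree at most $3d$, whose component $F_d$ satisfies
 \[
    \Lh(F_d)\ge \frac{1-\varepsilon}{6}\binom{d-1}2\, L(F)>0 .
 \]
\end{enumerate}
\end{thm}

In Section~\ref{sec_cost} we prove this for all standard multigradings, as Theorems~\ref{thm_family} and~\ref{thm_single}.
An important case is \emph{set-multilinearisation} \cite{nw}, where the variables are divided into $d$ sets and one keeps the monomials containing at most one variable from each set.
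There the factors $\binom d2$ and $\binom{d-1}2$ become $3^d-2^{d+1}+1$ and $3^d-3\cdot 2^d+3$.

The polynomials in Theorem~\ref{thm_intro_hom} are not homogeneous.
It is a separate question whether inhomogeneous intermediate results help when the output is a form.

\begin{problem}\label{prob_forms}
Is there a constant $C$ such that $\Lh(f)\le C\cdot L(f)$ for all forms $f$ of all degrees?
\end{problem}

Separations of this kind are known in restricted models.
Nisan and Wigderson \cite{nw} obtained one for circuits of depth three, and Hrube\v{s} and Yehudayoff \cite{hy} for multilinear formulas.
Fournier, Limaye, Srinivasan and Tavenas \cite{flst} obtained one for formulas whose variables carry different weights.
Chatterjee and Hrube\v{s} \cite{ch} proved a quadratic lower bound for homogeneous non-commutative circuits computing an ordered symmetric polynomial, which has inhomogeneous circuits of nearly linear size.
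For unrestricted commutative circuits we know of no earlier sequence of forms with $\Lh(f)/L(f)$ unbounded.
The answer to Problem~\ref{prob_forms} is also negative.

\begin{thm}\label{thm_intro_forms}
For every field $\kk$ there is a constant $c>0$ such that for every $d\ge3$ some form $f$ of degree $d$ over $\kk$ satisfies
\[
   \Lh(f)\ge c\,(d-1)\,L(f) \qquad\text{and}\qquad 0<L(f)\le 2^{O(d\log d)}.
\]
If $\kk$ is infinite, one can take $c=1/25$.
\end{thm}

In particular, the ratio can be of order $\log L(f)/\log\log L(f)$.
The proof is in Section~\ref{sec_forms}, together with a set-multilinear analogue in which the ratio is exponential in $d$.

\begin{rem}
Our polynomials are built from linear combinations of monomials with coefficients $0$ and $1$ chosen at random, so they are not explicit.
The results concern the number of multiplications.
Up to constant factors they also hold for the number of nodes in circuits with weighted sums of unbounded fan-in.
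We make no claim about the measure which charges for every single addition.
\end{rem}

\subsection{Overview}

Section~\ref{sec_basics} relates homogeneous circuits to decompositions of three-way tensors whose entries are forms.
Each term of such a decomposition has a \emph{type}, namely the triple of degrees of its factors.
Our polynomials consist of about $d^2/2$ blocks, and the goal is to show that each block needs terms of its own type.
Since the types differ, the costs of the blocks then add up.

Section~\ref{sec_substitution} contains the central argument.
Suppose the first factors of a block are forms of degree $i$ whose coefficients are independent variables.
A form of lower degree has far fewer coefficients, so a few linear substitutions remove every term whose first factor has degree less than $i$.
After doing this in all three directions, only terms of the correct type are left.
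However, so many independent variables would dominate the size of the circuit.
We show that random linear forms in far fewer variables allow essentially the same substitutions.
Sections~\ref{sec_cost} and~\ref{sec_forms} deduce the theorems.

The substitution method goes back to Pan \cite{pan}.
We use it in terms of spaces of slices, as in \cite{aft} and \cite[\S\S2.4, 3.2]{bpr}.
Sorting the terms of a decomposition into types, and counting these by projections, is the approach to direct sums in \cite[\S4.1]{bpr}.
Substitution is combined with a count of parameters in Shitov's counterexample to the additivity of tensor rank \cite{shitov}.
Sets of variables of very different sizes are used for lower bounds in \cite{lst}, and our forms play the role of the weighted variables of \cite{flst}.

\section{Circuits and graded decompositions}\label{sec_basics}

This section fixes the gradings and the parameters.
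A reader interested only in the ordinary degree may take $m=1$ throughout.

\subsection{Multigradings}

Suppose the variables are divided into $m$ sets, and give the variables in the $\kappa$-th set the $\kappa$-th unit vector of $\NN^m$ as their degree.
From now on, the word \emph{homogeneous} and the symbol $\Lh$ refer to this grading.
We write $\bi\le\bj$ for the coordinatewise order and $|\bi|$ for the sum of the coordinates.

Fix $\bd=(d_1,\dotsc,d_m)$ with all $d_\kappa\ge1$ and $|\bd|\ge2$, and let $\cD=\{\bi\in\NN^m\mid \bi\le\bd\}$.
The component of degree $\bk$ of a polynomial $F$ is denoted by $F_\bk$, and $\cF_{\le\bd}=\{F_\bk\mid F\in\cF,\ \bk\in\cD\}$.
Let $\tau_2$ be the number of ordered pairs of non-zero degrees with sum at most $\bd$.
Let $\tau_3$ be the number of ordered triples of non-zero degrees with sum equal to $\bd$.
Then $\tau_3\le\tau_2$.
Replacing each gate $uv$ by the products $u_\bj v_\bl$ for the pairs $(\bj,\bl)$ counted by $\tau_2$, we get
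\begin{equation}\label{equ_upper}
   \Lh(\cF_{\le\bd})\le\tau_2\,L(\cF).
\end{equation}

\begin{example}\label{ex_counts}
If $m=1$ and $\bd=d$, then $\tau_2=\binom d2$ and $\tau_3=\binom{d-1}2$.
If $m=d$ and $\bd=(1,\dotsc,1)$, then $\tau_2=3^d-2^{d+1}+1$ and $\tau_3=3^d-3\cdot2^d+3$.
In the second case, gates of degree outside $\cD$ are of no use for outputs of degree in $\cD$, so $\Lh$ is the complexity for set-multilinear circuits.
\end{example}

\subsection{Auxiliary variables and parameters}

Write $\bi\prec\bj$ if $i_\kappa<j_\kappa$ for the last $\kappa$ at which $\bi$ and $\bj$ differ.
This is a total order on $\NN^m$ compatible with addition.

\begin{lem}\label{lem_ring}
For every integer $\Lambda\ge2$ there is a polynomial ring $R$, graded as above, such that the numbers $\rho_\bi=\dim R_\bi$ satisfy
\begin{equation}\label{equ_gap}
   \Lambda\rho_\bi\le\rho_\bj \qquad\text{for all $\bi\prec\bj$ in $\cD$.}
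\end{equation}
For $m=1$ one can have $\rho_d\le(\Lambda d)^d$.
\end{lem}

\begin{proof}
Set $P_0=1$ and, recursively, $\sigma_\kappa=\Lambda d_\kappa P_{\kappa-1}$ and $P_\kappa=P_{\kappa-1}\binom{\sigma_\kappa+d_\kappa-1}{d_\kappa}$.
Take $\sigma_\kappa$ variables in the $\kappa$-th set, so that $\rho_\bi=\prod_\kappa\binom{\sigma_\kappa+i_\kappa-1}{i_\kappa}$.
Within $\cD$, increasing $i_\kappa$ by one multiplies the $\kappa$-th factor by at least $\sigma_\kappa/d_\kappa=\Lambda P_{\kappa-1}$.
The product of the preceding factors always lies between $1$ and $P_{\kappa-1}$.
This gives \eqref{equ_gap}.
For $m=1$ we have $\rho_d\le\sigma_1^d$.
\end{proof}

\begin{notation}\label{not_parameters}
Fix $0<\delta<1/3$ and put $\tau=6\tau_2$ and $\Lambda=\lceil2\tau/\delta\rceil$.
Let $R$ be the ring from Lemma~\ref{lem_ring}, let $\FF$ be its field of fractions, and let $\rho=\rho_\bd$.
The variables of $R$ are called \emph{auxiliary}.
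By \eqref{equ_gap}, the $\rho_\bi$ for $\bi\in\cD$ are distinct integers between $1$ and $\rho$, hence $|\cD|\le\rho$.
Finally, set
\[
   q=\bigl(2\lceil1000\,\tau\rho/\delta\rceil\bigr)^2,\qquad M=q^4,\qquad N=q^8,\qquad \Gamma=\{1,\dotsc,M\}^2 .
\]
Thus $M$ is even and $|\Gamma|=N$.
\end{notation}

\subsection{Graded decompositions}

Let $A$, $B$, $C$ be finite dimensional vector spaces over $\kk$.
For $a\in A\otimes R_\bi$, $b\in B\otimes R_\bj$ and $c\in C\otimes R_\bl$, the product $a\otimes b\otimes c$ is taken over $R$, so it lies in $A\otimes B\otimes C\otimes R_{\bi+\bj+\bl}$.
We may also view it as a simple three-way tensor over $\FF$.

\begin{defin}
Let $\bk\in\cD$.
A \emph{graded decomposition} of $p\in A\otimes B\otimes C\otimes R_\bk$ is an expression
\begin{equation}\label{equ_decomposition}
   p=\sum_t \hat a_t\otimes\hat b_t\otimes\hat c_t,\qquad
   \hat a_t\in A\otimes R_{\bi_t},\quad \hat b_t\in B\otimes R_{\bj_t},\quad \hat c_t\in C\otimes R_{\bl_t},
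\end{equation}
with $\bi_t,\bj_t,\bl_t\in\cD$ and $\bi_t+\bj_t+\bl_t=\bk$.
The triple $(\bi_t,\bj_t,\bl_t)$ is the \emph{type} of the $t$-th term.
Terms may be zero, and the types are part of the data.
\end{defin}

Such decompositions arise from circuits by a version of Strassen's argument for quadratic forms \cite{strassen}.
Adjoin to $R$ a set $Z$ of \emph{main} variables, each with a unit vector as its degree.
For $f\in R[Z]$, let $f^{(e)}$ be the part of $f$ of total degree $e$ in the main variables.

\begin{lem}\label{lem_circuit}
Suppose a homogeneous circuit with non-zero gates $g_t=u_tv_t$ computes a polynomial $f\in R[Z]$.
Assume $f$ is homogeneous of degree $\bk$ and $f=f^{(e)}$ for some $e\ge2$.
Then
\[
   f=\sum_t w_t\,u_t^{(1)}v_t^{(1)},
\]
where each $w_t$ is either zero or homogeneous of degree $\bk-\deg u_t-\deg v_t$, and $w_t=w_t^{(e-2)}$.
\end{lem}

\begin{proof}
Let $I$ be the ideal generated by the products $u_t^{(1)}v_t^{(1)}$.
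We claim that $g_t^{(s)}\in I$ for all $t$ and all $s\ge2$.
Indeed, $g_t^{(s)}=\sum_{i+j=s}u_t^{(i)}v_t^{(j)}$.
A summand with $i\ge2$ or $j\ge2$ lies in $I$ by induction on $t$, and the only other possibility is $i=j=1$.
It follows that $f\in I$.
The generators of $I$ are homogeneous for the $\NN^m$-grading and for the degree in $Z$.
Hence the coefficients $w_t$ can be chosen homogeneous for both.
\end{proof}

\section{Random linear forms and the substitution method}\label{sec_substitution}

In this section $\kk$ is algebraically closed.
We keep Notation~\ref{not_parameters}.

\subsection{Slices and good families}

A \emph{family in $A\otimes R_\bi$} is a tuple $a=(a_\gamma)_{\gamma\in\Gamma}$ of elements of that space.
If $A=\kk^n$, then giving $a$ is the same as giving its $n$ \emph{coordinate tuples} $\alpha^1,\dotsc,\alpha^n\in R_\bi^\Gamma$, where $a_\gamma=(\alpha^1_\gamma,\dotsc,\alpha^n_\gamma)$.

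\begin{notation}\label{not_K}
Let $a$, $b$, $c$ be families in $A\otimes R_\bi$, $B\otimes R_\bj$, $C\otimes R_\bl$, with $\bi+\bj+\bl\le\bd$.
We put
\[
   p(a,b,c)=\sum_{\gamma\in\Gamma}a_\gamma\otimes b_\gamma\otimes c_\gamma .
\]
To a graded decomposition \eqref{equ_decomposition} of $p(a,b,c)$ we attach two vector spaces over $\kk$:
\[
   V=\sum_t R_{\bi_t}\cdot(\hat b_t\otimes\hat c_t)\subset B\otimes C\otimes R_{\bi+\bj+\bl},\qquad
   K=\Bigl\{\alpha\in R_\bi^\Gamma \Bigm| \sum_\gamma\alpha_\gamma\, b_\gamma\otimes c_\gamma\in V\Bigr\}.
\]
\end{notation}

The slices of $p(a,b,c)$ in the direction of $A$ lie in $V$.
In other words, $K$ contains the coordinate tuples of $a$.
We will show that if these few tuples are random, then $K$ is almost the whole space.

\begin{defin}\label{def_good}
Let $\bi\in\cD$ and $n\in\{q^5,q^6,q^7\}$.
A family $a$ in $\kk^n\otimes R_\bi$ is \emph{good} if
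\[
   \codim K\le\delta N/2
\]
for all $B$, $C$ of dimension at most $n/q$, all $b$, $c$ as in Notation~\ref{not_K}, and all graded decompositions of $p(a,b,c)$ with at most $\tau N$ terms.
\end{defin}

Note that $b$ and $c$ are allowed to depend on $a$.
To find good families we use the following theorem of R\'onyai, Babai and Ganapathy \cite{rbg}.
Suppose finitely many polynomials in $E$ variables over a field have degrees adding up to at most $D$.
Their \emph{zero pattern} at a point records which of them vanish there.
Then at most $\binom{D+E}{E}\le(D+1)^E$ zero patterns occur.

\begin{lem}\label{lem_evasion}
Let $\Phi$ and $\Psi$ be matrices with the same number of rows, whose entries are polynomials of degree at most two in a tuple of parameters $\xi$.
Put
\[
   K(\xi)=\{\alpha\mid \Phi(\xi)\alpha\in\im\Psi(\xi)\}.
\]
Choose $\alpha^1,\dotsc,\alpha^n$ in the source of $\Phi$, with entries independent and uniform in $\{0,1\}$.
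Suppose $E\ge2$ is an upper bound for $n$, for the number of parameters, and for the numbers of rows and of columns of $(\Phi\mid\Psi)$.
Then for every integer $h\ge1$ the event
\[
   \text{there is $\xi$ with $\codim K(\xi)\ge h$ and $\alpha^1,\dotsc,\alpha^n\in K(\xi)$}
\]
has probability at most $E^{7E}\,2^{-nh}$.
\end{lem}

\begin{proof}
Suppose such a $\xi$ exists. In particular, $h\le E$.
Choose a set $I$ of columns of $\Psi(\xi)$ which form a basis of its image.
Choose a set $J$ of $h$ columns of $\Phi(\xi)$ which are independent modulo that image.
Then choose $|I|+h$ rows on which these columns form an invertible matrix.
There are at most $4^E$ possible triples of sets.

Fix one such triple, and fix the entries of all $\alpha^s$ outside $J$.
For any $\xi$ as above which admits this triple, there are vectors $\beta^s$ with
\[
   \Phi_J(\xi)\,\alpha^s_J+\Psi_I(\xi)\,\beta^s=-\Phi_{J^c}(\xi)\,\alpha^s_{J^c}.
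\]
Cramer's rule on the chosen rows gives $\alpha^s_j=P_{s,j}(\xi)/Q(\xi)$ for $j\in J$, with $Q(\xi)\ne0$.
The polynomials $P_{s,j}$ have degree at most $2E$ and depend only on the data that we fixed.
Each $\alpha^s_j$ is $0$ or $1$, so these $nh$ entries are determined by the zero pattern of the $P_{s,j}$ at $\xi$.
Since $nh\le E^2$, at most $(2E^3+1)^E$ of the $2^{nh}$ choices of the entries can occur.
The probability is therefore at most $(8E^3+4)^E\,2^{-nh}\le E^{7E}\,2^{-nh}$.
\end{proof}

\begin{prop}\label{prop_good}
Let $\bi\in\cD$ and $n\in\{q^5,q^6,q^7\}$.
Choose a family in $\kk^n\otimes R_\bi$ whose coefficients in the monomial basis are independent and uniform in $\{0,1\}$.
Then it is good with probability at least $1-2^{-q}$.
\end{prop}

\begin{proof}
After padding with zeros, it suffices to consider $B=C=\kk^{n/q}$ and decompositions with exactly $\tau N$ terms.
Set $E=4\tau\rho Nn/q$.
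There are at most $\rho^{2\tau N+2}\le E^E$ choices of $\bj$, $\bl$ and the types of the terms.
Fix one of them.

Let $\xi$ consist of the coefficients of all $b_\gamma$, $c_\gamma$, $\hat b_t$ and $\hat c_t$.
These are at most $2(N+\tau N)\rho n/q\le E$ parameters.
Consider the linear maps
\[
   \Phi(\xi)\colon(\alpha_\gamma)\mapsto\sum_\gamma\alpha_\gamma\,b_\gamma\otimes c_\gamma,\qquad
   \Psi(\xi)\colon(\beta_t)\mapsto\sum_t\beta_t\,\hat b_t\otimes\hat c_t,
\]
defined on $R_\bi^\Gamma$ and on $\bigoplus_tR_{\bi_t}$ respectively.
Their entries are quadratic in $\xi$, and $K(\xi)$ is the space $K$ of Notation~\ref{not_K}.
The matrix $(\Phi\mid\Psi)$ has at most $(n/q)^2\rho\le E$ rows and at most $(N+\tau N)\rho\le E$ columns, and $n\le E$.
As $K$ contains the coordinate tuples of the family, we can apply Lemma~\ref{lem_evasion} with $h=\lceil\delta N/2\rceil$.
Summing over the choices of degrees, the family fails to be good with probability at most $E^{8E}\,2^{-\delta Nn/2}$.

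We have $E\le4\tau\rho q^{14}\le q^{15}$, $\log_2q\le\sqrt q$, and $\sqrt q\ge2000\,\tau\rho/\delta$.
Hence
\[
   8E\log_2E\le120E\sqrt q=\frac{480\,\tau\rho Nn}{\sqrt q}\le\frac{\delta Nn}4 .
\]
So the probability of failure is at most $2^{-\delta Nn/4}\le2^{-q}$.
\end{proof}

\subsection{Removing the terms of low degree}

A good family can be exchanged for another family, in such a way that all terms with a first factor of too low degree disappear.
Moreover, most members of the new family can be put in general position over $\FF$.

\begin{lem}\label{lem_substitution}
Let $a$ be a good family in $\kk^n\otimes R_\bi$, and let $b$, $c$ be as in Notation~\ref{not_K} with $\dim B,\dim C\le n/q$.
Fix a graded decomposition \eqref{equ_decomposition} of $p(a,b,c)$ with at most $\tau N$ terms.
Then there is a subset $G\subset\Gamma$ with $|G|\ge(1-\delta)N$ and the following property.
For every $n'\ge1$ and every non-zero polynomial $P$ over $\FF$ on the space $(\FF^{n'})^G$, there is a family $a'$ in $\kk^{n'}\otimes R_\bi$ such that
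\begin{enumerate}
 \item\label{item_general} $P\bigl((a'_\gamma)_{\gamma\in G}\bigr)\ne0$, and
 \item\label{item_removed} $p(a',b,c)=\sum_{t:\ \bi_t\succeq\bi}\hat a'_t\otimes\hat b_t\otimes\hat c_t$ for some $\hat a'_t\in\kk^{n'}\otimes R_{\bi_t}$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $V'\subset V$ and $K'\subset K$ as in Notation~\ref{not_K}, but using only the terms with $\bi_t\succeq\bi$.
By \eqref{equ_gap},
\[
   \dim K/K'\le\dim V/V'\le\sum_{t:\ \bi_t\prec\bi}\rho_{\bi_t}\le\frac{\tau N\rho_\bi}{\Lambda}\le\frac{\delta N\rho_\bi}2 .
\]
Since $a$ is good, this gives $\dim K'\ge(1-\delta)N\rho_\bi$.

Let $\FF K'\subset\FF^\Gamma$ be the span of $K'$ over $\FF$.
Choose $G\subset\Gamma$ such that the coordinate projection $\FF K'\to\FF^G$ is an isomorphism.
This projection embeds $K'$ in $R_\bi^G$.
Thus $|G|\rho_\bi\ge\dim K'$, and $|G|\ge(1-\delta)N$.

Consider the families $a'$ whose $n'$ coordinate tuples all lie in $K'$.
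For such a family every slice of $p(a',b,c)$ lies in $V'$, which is precisely \ref{item_removed}.
To obtain \ref{item_general}, write the coordinate tuples as linear combinations of a basis of $K'$, with unknown coefficients.
This basis projects to a spanning set of $\FF^G$, so $P$ becomes a non-zero polynomial over $\FF$ in the unknowns.
Since $\kk$ is infinite, the polynomial is non-zero at some point with coordinates in $\kk$.
\end{proof}

After permuting the three factors, the lemma applies also when the good family is $b$ or $c$.

\subsection{Counting the terms of the correct type}

Let $e_1,\dotsc,e_M$ be the standard basis of $\kk^M$.

\begin{prop}\label{prop_main}
Let $\bi+\bj+\bl\le\bd$.
Let $b$ and $c$ be good families in $\kk^{q^6}\otimes R_\bj$ and $\kk^{q^5}\otimes R_\bl$.
Suppose that either
\begin{enumerate}
 \item\label{item_case_good} $a$ is a good family in $\kk^{q^7}\otimes R_\bi$, or
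 \item\label{item_case_outputs} $\bi=0$ and $a$ is the family in $\kk^M\otimes R_0$ given by $a_{(\mu,\nu)}=e_\mu$.
\end{enumerate}
Then every graded decomposition of $p(a,b,c)$ with at most $\tau N$ terms has at least $(1-3\delta)N$ terms of type $(\bi,\bj,\bl)$.
\end{prop}

\begin{proof}
We replace $a$, $b$ and $c$ in turn by means of Lemma~\ref{lem_substitution}.
Each replacement deletes some terms and keeps the types of the others.
Each time we ask for certain vectors to be linearly independent over $\FF$.
For this it suffices to exhibit one point of $(\FF^{n'})^G$ at which they are independent, because we can then take for $P$ a product of minors which is non-zero at that point.

In case~\ref{item_case_good}, apply the lemma to $a$ with $n'=M$.
This is allowed, since the other two spaces have dimension at most $q^6$.
We obtain a set $G_A$ and a family $a'$ such that, for each $\nu$, the vectors $a'_{(\mu,\nu)}$ with $(\mu,\nu)\in G_A$ are independent.
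Indeed, this condition holds at the point $a'_{(\mu,\nu)}=e_\mu$.
In case~\ref{item_case_outputs}, take $a'=a$ and $G_A=\Gamma$.
In both cases all remaining terms have $\bi_t\succeq\bi$.

Next apply the lemma to $b$ in the resulting decomposition of $p(a',b,c)$, again with $n'=M$.
The other two spaces now have dimensions $q^4$ and $q^5$.
We obtain a set $G_B$ and a family $b'$ such that the tensors $a'_\gamma\otimes b'_\gamma$ with $\gamma\in G_A\cap G_B$ are independent.
By the choice of $a'$, this condition holds at the point $b'_{(\mu,\nu)}=e_\nu$.

Finally, apply the lemma to $c$ in the resulting decomposition of $p(a',b',c)$, with $n'=N$.
The other two spaces both have dimension $q^4$.
We obtain a set $G_C$ and a family $c'$ such that the vectors $c'_\gamma$ with $\gamma\in G_C$ are independent.

Every term which survives all three steps satisfies $\bi_t\succeq\bi$, $\bj_t\succeq\bj$ and $\bl_t\succeq\bl$.
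Since $\bi_t+\bj_t+\bl_t=\bi+\bj+\bl$, its type is $(\bi,\bj,\bl)$.
Now view $p(a',b',c')$ as a matrix in $(\FF^M\otimes\FF^M)\otimes\FF^N$.
Each surviving term has rank at most one.
On the other hand, the matrix equals $UW^{T}$, where $U$ has the $N$ columns $a'_\gamma\otimes b'_\gamma$ and $W$ has the $N$ columns $c'_\gamma$.
By Sylvester's inequality its rank is at least
\[
   |G_A\cap G_B|+|G_C|-N\ge(1-3\delta)N .
\]
Hence at least this many terms survive.
\end{proof}

\section{The cost of homogenisation}\label{sec_cost}

We return to an arbitrary field $\kk$.
All polynomials below are defined over its prime field.
A circuit over $\kk$ is also a circuit over the algebraic closure, so Section~\ref{sec_substitution} is available for the lower bounds.

\begin{notation}\label{not_construction}
For each non-zero $\bj\in\cD$ choose a unit vector $\be(\bj)\le\bj$ and put $\bj^-=\bj-\be(\bj)$.
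Introduce three new sets of main variables of degree $\be(\bj)$, of sizes $q^7$, $q^6$ and $q^5$.
Denote their linear spans by $A_\bj$, $B_\bj$ and $C_\bj$.
By Proposition~\ref{prop_good} there are families
\[
   a_\bj \text{ in } A_\bj\otimes R_{\bj^-},\qquad
   b_\bj \text{ in } B_\bj\otimes R_{\bj^-},\qquad
   c_\bj \text{ in } C_\bj\otimes R_{\bj^-},
\]
with coefficients $0$ and $1$, which are good over the algebraic closure of $\kk$.
We regard their members $a_{\bj,\gamma}$, $b_{\bj,\gamma}$, $c_{\bj,\gamma}$ as polynomials.
They are homogeneous of degree $\bj$ and linear in the main variables.
Summing over all non-zero $\bj\in\cD$, we define the inhomogeneous polynomials
\[
   x_\gamma=\sum_\bj a_{\bj,\gamma},\qquad y_\gamma=\sum_\bj b_{\bj,\gamma},\qquad z_\gamma=\sum_\bj c_{\bj,\gamma}.
\]
\end{notation}

These polynomials are cheap to compute.
There are at most $\rho^2$ monomials of $R$ with degree in $\cD$.
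All the spaces $(A_\bj\oplus B_\bj\oplus C_\bj)\otimes R_{\bj^-}$ together contain at most $3\rho^2q^7$ monomials.
Call the monomials of these two kinds \emph{basic}.
In order of increasing degree, each of them costs at most one multiplication.
By the choice of $q$, their number is at most
\begin{equation}\label{equ_basic}
   4\rho^2q^7\le\delta N/2 .
\end{equation}
Every polynomial in Notation~\ref{not_construction} is a linear combination of basic monomials.

\subsection{Families of polynomials}

For $\gamma=(\mu,\nu)$ with $\nu\le M/2$, write $\bar\gamma=(\mu,\nu+M/2)$.
Pairing the terms as in Winograd's algorithm for inner products \cite{winograd}, we define
\[
   F^\mu=\sum_{\gamma=(\mu,\nu),\ \nu\le M/2}(y_\gamma+z_{\bar\gamma})(y_{\bar\gamma}+z_\gamma),
   \qquad \cF=\{F^1,\dotsc,F^M\}.
\]

\begin{thm}\label{thm_family}
The family $\cF$ satisfies
\[
   L(\cF)\le(1+\delta)\frac N2\qquad\text{and}\qquad \Lh(\cF_{\le\bd})\ge(1-3\delta)\,\tau_2\,\frac N2 .
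\]
Consequently, over every field, $\tau_2$ is the least constant for which \eqref{equ_upper} holds for all families.
\end{thm}

\begin{proof}
The definition of $\cF$ involves $N/2$ products, so the first inequality follows from \eqref{equ_basic}.

Consider a homogeneous circuit of size $L$ computing $\cF_{\le\bd}$.
We may assume that its gates $u_tv_t$ are non-zero and that $L\le\tau_2N$.
Let $L_{\bj,\bl}$ be the number of $t$ with $\deg u_t=\bj$ and $\deg v_t=\bl$.
Fix non-zero $\bj$, $\bl$ with $\bk=\bj+\bl\le\bd$.
We claim that
\begin{equation}\label{equ_pairs}
   L_{\bj,\bl}+L_{\bl,\bj}\ge(1-3\delta)N .
\end{equation}

Each $F^\mu_\bk$ is quadratic in the main variables.
By Lemma~\ref{lem_circuit},
\begin{equation}\label{equ_outputs}
   F^\mu_\bk=\sum_t w_{t,\mu}\,u_t^{(1)}v_t^{(1)},
\end{equation}
where $w_{t,\mu}\in R$ is zero or homogeneous of degree $\bk-\deg u_t-\deg v_t$.
Put $\hat a_t=\sum_\mu w_{t,\mu}e_\mu$.
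Let $u_t^B$ and $u_t^C$ be the parts of $u_t^{(1)}$ in $B_\bj\otimes R$ and $C_\bl\otimes R$, and similarly for $v_t$.
The part of $F^\mu_\bk$ bilinear in $B_\bj$ and $C_\bl$ is $\sum_{\nu=1}^M b_{\bj,(\mu,\nu)}\,c_{\bl,(\mu,\nu)}$.
Taking this part of \eqref{equ_outputs} for all $\mu$ at once, we obtain
\[
   p(a,b_\bj,c_\bl)=\sum_t\bigl(\hat a_t\otimes u_t^B\otimes v_t^C+\hat a_t\otimes v_t^B\otimes u_t^C\bigr),
   \qquad\text{where } a_{(\mu,\nu)}=e_\mu .
\]
After dropping the zero terms, this is a graded decomposition with at most $2L\le\tau N$ terms.
The first term of the gate $t$ has type $(0,\bj^-,\bl^-)$ only if $(\deg u_t,\deg v_t)=(\bj,\bl)$.
The second term has this type only if $(\deg u_t,\deg v_t)=(\bl,\bj)$.
Now \eqref{equ_pairs} follows from Proposition~\ref{prop_main}\ref{item_case_outputs}, also when $\bj=\bl$.

Summing \eqref{equ_pairs} over the $\tau_2$ ordered pairs $(\bj,\bl)$ gives $2L\ge(1-3\delta)\tau_2N$.
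The last statement follows because $\delta$ can be arbitrarily small.
\end{proof}

\subsection{One component of one polynomial}

\begin{thm}\label{thm_single}
Suppose $|\bd|\ge3$ and let $F=\sum_{\gamma\in\Gamma}x_\gamma y_\gamma z_\gamma$.
Then
\[
   L(F)\le(1+\delta)N\qquad\text{and}\qquad \Lh(F_\bd)\ge(1-3\delta)\,\frac{\tau_3}6\,N .
\]
\end{thm}

\begin{proof}
Compute the basic monomials and the $N$ products $y_\gamma z_\gamma$.
Expanding each $x_\gamma$, we write $F$ as a sum in which every basic monomial is multiplied by one linear combination of these products.
By \eqref{equ_basic}, the total number of multiplications is at most $N+\delta N$.

Consider a homogeneous circuit of size $L$ computing $F_\bd$.
As before, we may assume that its gates are non-zero and that $L\le\tau_2N$.
By Lemma~\ref{lem_circuit},
\[
   F_\bd=\sum_t w_t\,u_t^{(1)}v_t^{(1)},
\]
where we omit the zero summands.
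All three factors in each summand are homogeneous and linear in the main variables.
Call a summand together with an ordering of its three factors an \emph{ordered summand}.
There are at most $6L$ of these, and each has a well defined ordered triple of degrees.

Fix non-zero $\bi$, $\bj$, $\bl$ with $\bi+\bj+\bl=\bd$.
The part of $F_\bd$ trilinear in $A_\bi$, $B_\bj$, $C_\bl$ is $p(a_\bi,b_\bj,c_\bl)$.
Each ordered summand contributes one term to it, obtained by projecting the three factors to $A_\bi\otimes R$, $B_\bj\otimes R$ and $C_\bl\otimes R$, in this order.
The non-zero terms form a graded decomposition with at most $6L\le\tau N$ terms.
Such a term has type $(\bi^-,\bj^-,\bl^-)$ only if the ordered summand has degrees $(\bi,\bj,\bl)$.
By Proposition~\ref{prop_main}\ref{item_case_good}, at least $(1-3\delta)N$ ordered summands have these degrees.
Summing over the $\tau_3$ triples gives $6L\ge(1-3\delta)\tau_3N$.
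\end{proof}

Theorem~\ref{thm_intro_hom} is the case $m=1$ of Theorems~\ref{thm_family} and~\ref{thm_single}, with $\delta=\varepsilon/4$.
The set-multilinear statements follow in the same way from Example~\ref{ex_counts}.

\section{Homogeneous and general circuits for forms}\label{sec_forms}

In this section $\delta=1/100$ and $f=F_\bd$ is the form from Theorem~\ref{thm_single}.
We compare the lower bound for $\Lh(f)$ with inhomogeneous circuits for the same form.
Write
\[
   f=\sum_{\gamma\in\Gamma}\sum_{\bi}a_{\bi,\gamma}\,h_{\bd-\bi,\gamma},
   \qquad\text{where}\quad h_{\bk,\gamma}=\sum_{\bj+\bl=\bk}b_{\bj,\gamma}\,c_{\bl,\gamma},
\]
and $\bi$, $\bj$, $\bl$ run over the non-zero elements of $\cD$.
Suppose that, for a fixed $\gamma$, all $h_{\bk,\gamma}$ with $\bk\in\cD\setminus\{\bd\}$ can be obtained from the $b_{\bj,\gamma}$ and $c_{\bl,\gamma}$ with $r$ multiplications.
Expanding the $a_{\bi,\gamma}$ in basic monomials, as in the previous proof, we get
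\begin{equation}\label{equ_form_upper}
   L(f)\le(r+\delta)N .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_intro_forms}]
Take $m=1$ and $\bd=d$.
The required $h_{k,\gamma}$ are coefficients of the product
\[
   \Bigl(\sum_{j=1}^{d-2}b_{j,\gamma}\,\lambda^{j-1}\Bigr)\Bigl(\sum_{l=1}^{d-2}c_{l,\gamma}\,\lambda^{l-1}\Bigr),
\]
which has degree at most $2d-6$ in $\lambda$.
If $\kk$ is infinite, evaluation and interpolation give $r=2d-5$.
Then Theorem~\ref{thm_single} and \eqref{equ_form_upper} imply
\[
   \frac{\Lh(f)}{L(f)}\ge\frac{0.97\,(d-1)(d-2)}{12\,(2d-4)}\ge\frac{d-1}{25}.
\]

If $\kk$ is finite, there is a constant $C_\kk$ such that, for every $e$, multiplication in the extension of $\kk$ of degree $e$ has tensor rank at most $C_\kk e$ over $\kk$, see \cite{cc} and \cite{ballet}.
The multiplication of two polynomials of degree less than $d$ is a restriction of the multiplication in the extension of degree $2d$.
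Thus we can take $r\le2C_\kk d$, and the ratio is again at least a positive constant times $d-1$.

Finally, $\tau$ and $\Lambda$ are $O(d^2)$, and $\rho\le(\Lambda d)^d$ by Lemma~\ref{lem_ring}.
Hence $N$ and $L(f)$ are at most $2^{O(d\log d)}$.
\end{proof}

\begin{prop}\label{prop_sml}
Over every field, and for every $d\ge3$, there is a non-zero set-multilinear form $f$ of degree $d$ such that every set-multilinear circuit for $f$ has size
$\Omega\bigl((3/2)^d\,d^{-2}\bigr)\cdot L(f)$.
\end{prop}

\begin{proof}
Take $m=d$ and $\bd=(1,\dotsc,1)$, and identify the elements of $\cD$ with subsets of $\{1,\dotsc,d\}$.
We use the fast subset convolution of \cite{bhkk}.
Fix $\gamma$.
For a set $T$ and $j\ge1$, let $U_{T,j}$ and $W_{T,j}$ be the sums of $b_{J,\gamma}$ and of $c_{J,\gamma}$, respectively, over all $J\subset T$ with $|J|=j$.
By inclusion and exclusion,
\[
   h_{S,\gamma}=\sum_{T\subset S}(-1)^{|S\setminus T|}\sum_{j+l=|S|}U_{T,j}W_{T,l}.
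\]
So \eqref{equ_form_upper} holds with $r=2^d\binom d2$.
Since $\tau_3=3^d-3\cdot2^d+3$, the claim follows from Theorem~\ref{thm_single}.
\end{proof}

For forms of degree $d$ with the ordinary grading, Theorem~\ref{thm_intro_forms} and \eqref{equ_strassen} place the supremum of $\Lh(f)/L(f)$ between $\Omega(d)$ and $\binom d2$.
We do not know its exact order of growth.

\begin{thebibliography}{99}

\bibitem{aft} B.~Alexeev, M.~A. Forbes, and J.~Tsimerman,
\emph{Tensor rank: some lower and upper bounds},
in Proc. 26th IEEE Conference on Computational Complexity, 2011, pp.~283--291.

\bibitem{ballet} S.~Ballet,
\emph{Curves with many points and multiplication complexity in any extension of $\mathbb F_q$},
Finite Fields Appl., 5 (1999), pp.~364--377.

\bibitem{bhkk} A.~Bj\"orklund, T.~Husfeldt, P.~Kaski, and M.~Koivisto,
\emph{Fourier meets M\"obius: fast subset convolution},
in Proc. 39th ACM Symposium on Theory of Computing, 2007, pp.~67--74.

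\bibitem{bpr} J.~Buczy\'nski, E.~Postinghel, and F.~Rupniewski,
\emph{On Strassen's rank additivity for small three-way tensors},
SIAM J. Matrix Anal. Appl., 41 (2020), pp.~106--133.

\bibitem{bcs} P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi,
\emph{Algebraic Complexity Theory}, Springer, 1997.

\bibitem{ch} P.~Chatterjee and P.~Hrube\v{s},
\emph{New lower bounds against homogeneous non-commutative circuits},
in Proc. 38th Computational Complexity Conference, 2023.

\bibitem{cc} D.~V. Chudnovsky and G.~V. Chudnovsky,
\emph{Algebraic complexities and algebraic curves over finite fields},
J. Complexity, 4 (1988), pp.~285--316.

\bibitem{flst} H.~Fournier, N.~Limaye, S.~Srinivasan, and S.~Tavenas,
\emph{On the power of homogeneous algebraic formulas},
in Proc. 56th ACM Symposium on Theory of Computing, 2024.

\bibitem{hy} P.~Hrube\v{s} and A.~Yehudayoff,
\emph{Homogeneous formulas and symmetric polynomials},
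Comput. Complexity, 20 (2011), pp.~559--578.

\bibitem{lst} N.~Limaye, S.~Srinivasan, and S.~Tavenas,
\emph{Superpolynomial lower bounds against low-depth algebraic circuits},
in Proc. 62nd IEEE Symposium on Foundations of Computer Science, 2021, pp.~804--814.

\bibitem{nw} N.~Nisan and A.~Wigderson,
\emph{Lower bounds on arithmetic circuits via partial derivatives},
Comput. Complexity, 6 (1996/97), pp.~217--234.

\bibitem{pan} V.~Ya. Pan,
\emph{Methods of computing values of polynomials},
Russian Math. Surveys, 21 (1966), pp.~105--136.

\bibitem{rbg} L.~R\'onyai, L.~Babai, and M.~K. Ganapathy,
\emph{On the number of zero-patterns of a sequence of polynomials},
J. Amer. Math. Soc., 14 (2001), pp.~717--735.

\bibitem{shitov} Y.~Shitov,
\emph{Counterexamples to Strassen's direct sum conjecture},
Acta Math., 222 (2019), pp.~363--379.

\bibitem{sy} A.~Shpilka and A.~Yehudayoff,
\emph{Arithmetic circuits: a survey of recent results and open questions},
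Found. Trends Theor. Comput. Sci., 5 (2010), pp.~207--388.

\bibitem{strassen} V.~Strassen,
\emph{Vermeidung von Divisionen},
J. Reine Angew. Math., 264 (1973), pp.~184--202.

\bibitem{winograd} S.~Winograd,
\emph{A new algorithm for inner product},
IEEE Trans. Comput., C-17 (1968), pp.~693--694.

\end{thebibliography}

\end{document}
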